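\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\bN{\mathbb N}\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bQ{\mathbb Q}
\def\bb{\mathbf b}\def\be{\mathbf e}\def\bff{\mathbf f}\def\bi{\mathbf i}
\def\bp{\mathbf p}\def\bq{\mathbf q}\def\bt{\mathbf t}\def\bv{\mathbf v}
\def\bx{\mathbf x}\def\by{\mathbf y}\def\bP{\mathbf P}\def\bzero{\mathbf 0}
\def\bxi{{\boldsymbol\xi}}\def\bbet{{\boldsymbol\beta}}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cE{\mathcal E}
\def\cF{\mathcal F}\def\cG{\mathcal G}\def\cI{\mathcal I}\def\cM{\mathcal M}
\def\cN{\mathcal N}\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cS{\mathcal S}
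\def\cV{\mathcal V}\def\cW{\mathcal W}\def\cX{\mathcal X}
\def\sG{\mathsf G}\def\sQ{\mathsf Q}\def\sL{\mathsf L}
\def\eps{\varepsilon}\def\del{\delta}\def\lam{\lambda}
\def\sig{\sigma}\def\ome{\omega}
\def\d{\,\mathrm d}\def\le{\leqslant}\def\ge{\geqslant}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Counting multiplicative approximations on manifolds]
{An asymptotic formula for multiplicative diophantine approximation on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11J83 (primary); 11K60, 37A17 (secondary)}
\keywords{Gallagher's theorem, diophantine approximation, manifolds, unipotent flows}

\begin{abstract}
We count the multiplicative approximations to a typical point on a smooth,
non-degenerate submanifold of $\bR^k$. The outcome is an asymptotic formula
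with a power saving, valid in every dimension and codimension, for every
non-increasing approximation function and every inhomogeneous shift. First
moments are computed on very short intervals, which produces a martingale
structure. The remaining correlations are transferred to Lebesgue measure by
means of unipotent flows.
\end{abstract}

\maketitle

\section{Introduction}

Littlewood's conjecture predicts that
$\liminf_{n\to\infty} n\|nx_1\|\cdot\|nx_2\|=0$ for all $x_1,x_2\in\bR$, where
$\|\cdot\|$ is the distance to $\bZ$. It is still open, but the behaviour of a
typical vector has long been understood. Let $k\ge2$, $\by\in\bR^k$ and
$\psi:\bN\to[0,1)$. For $\bx\in\bR^k$, let $\cN(\bx;N)$ be the number of
positive integers $n\le N$ such that
\begin{equation}\label{ineq}
\|nx_1-y_1\|\cdots\|nx_k-y_k\|<\psi(n).
\end{equation}

\begin{thm}[Gallagher \cite{Gal}, 1962]
Let $\by=\bzero$, and let $\psi$ be non-increasing. For almost every
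$\bx\in\bR^k$, the inequality \eqref{ineq} has finitely or infinitely many
solutions according as the series
\begin{equation}\label{series}
\sum_{n=1}^\infty\psi(n)(\log n)^{k-1}
\end{equation}
converges or diverges.
\end{thm}

Write $A_n^\times$ for the set of $\bx\in[0,1)^k$ satisfying \eqref{ineq}, and
$\lam$ for Lebesgue measure on $[0,1)^k$. The mean value of $\cN(\bx;N)$ is
\[
\Psi(N)=\sum_{n\le N}\lam(A_n^\times).
\]
Here $\lam(A_n^\times)=1$ if $\psi(n)\ge2^{-k}$, and otherwise
\begin{equation}\label{volume}
\lam(A_n^\times)=2^k\psi(n)\sum_{j=0}^{k-1}\frac{(-\log(2^k\psi(n)))^j}{j!},
\end{equation}
read as $0$ if $\psi(n)=0$. Wang and Yu \cite{WY} sharpened Gallagher's theorem
to an asymptotic formula for the number of solutions. Chow and Technau \cite{CT}
gave variants, as well as a counting theorem on fibres. Our purpose is to obtain
the asymptotic formula when $\bx$ is confined to a manifold.

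\subsection{Diophantine approximation on manifolds}

Throughout, smooth means $C^\infty$. A smooth map into $\bR^k$ is
\emph{non-degenerate} at a point if its partial derivatives of positive order
there span $\bR^k$. A submanifold is \emph{non-degenerate} if its
parametrisations have this property almost everywhere. Null sets on a manifold
are those of the induced Lebesgue measure.

Kleinbock and Margulis \cite{KM} proved that if $\by=\bzero$ and
$\psi(n)=n^{-1-\eps}$, then \eqref{ineq} has finitely many solutions at almost
every point of a non-degenerate manifold. For simultaneous approximation, the
full analogue of Khintchine's theorem on such manifolds was completed by
Beresnevich--Yang \cite{BY} and Beresnevich--Datta \cite{BD}.

\subsection{Multiplicative approximation on manifolds}

The assertion that Gallagher's theorem holds on every non-degenerate manifold is
called the Multiplicative Dream Theorem by Chow and Yu
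\cite[Conjecture 1.4]{CYu}. They confirmed it in the following case.

\begin{thm}[Chow--Yu, 2024]\label{ChowYu}
Let $k\ge5$, and let $\cM\subset\bR^k$ be a smooth hypersurface with nowhere
vanishing Gaussian curvature. Let $\by\in\bR^k$, and let $\psi$ be
non-increasing. For almost every $\bx\in\cM$, the inequality \eqref{ineq} has
finitely or infinitely many solutions according as \eqref{series} converges or
diverges.
\end{thm}

Their convergence argument works for $k\ge3$ and does not use monotonicity. They
also treat generic hyperplanes; for planar lines, see Chow--Yang \cite{CYang}.
When $\by=\bzero$, the convergence theory is due to Badziahin--Levesley
\cite{BL} for planar curves, and has been extended to all non-degenerate
manifolds by Beresnevich--Datta--Yang \cite{BDY} and by
Chow--Srivastava--Technau--Yu \cite{CSTY}. Datta and Jana \cite{DJ} have just
settled the divergence theory for planar curves, again with $\by=\bzero$. None
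of these theorems gives the asymptotic number of solutions. Our main result does
so, on every smooth, non-degenerate manifold.

\begin{thm}[Counting theorem]\label{main}
Let $k\ge2$. There exists $c=c(k)>0$ with the following property. Let $\cM$ be a
smooth, non-degenerate submanifold of $\bR^k$, let $\by\in\bR^k$, and let
$\psi:\bN\to[0,1)$ be non-increasing. Then, for almost every $\bx\in\cM$,
\[
\cN(\bx;N)=\Psi(N)+O\bigl(\Psi(N)^{1-c}+1\bigr)\qquad(N\in\bN),
\]
where the implied constant does not depend on $N$.
\end{thm}

For non-increasing $\psi$, the function $\Psi$ is bounded if and only if
\eqref{series} converges. To see this from \eqref{volume}, note that the terms
with $\psi(n)<n^{-2}$ are immaterial, and that either condition forces
$n\psi(n)\to0$. Thus the conjecture follows, with an arbitrary shift.

\begin{cor}[Multiplicative Dream Theorem]
In the setting of Theorem \ref{main}, for almost every $\bx\in\cM$, the
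inequality \eqref{ineq} has finitely or infinitely many solutions according as
\eqref{series} converges or diverges.
\end{cor}

For example, if $\eps>0$ then, for almost every real $x$,
\[
\#\{n\le N: n\|nx\|\cdot\|nx^2\|\cdots\|nx^k\|<\eps\}
\sim\frac{2^k\eps}{k!}(\log N)^k.
\]

\begin{rem}
The series \eqref{series} may diverge arbitrarily slowly, and this is where the
difficulty lies. Our proof gives $c\gg k^{-4}$, with an absolute implied
constant.
\end{rem}

\subsection{The method}

From \cite{CYu} we take the plan of cutting the hyperbolic region into boxes and
comparing moments with their Lebesgue counterparts. There the comparison is made
through Fourier decay, of which a curve has too little. After reducing to
curves, we proceed as follows.

\begin{enumerate}
\item We compute the mean number of solutions in a box over most intervals of
the curve that are only slightly longer than the scale on which this number
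varies. The exceptional intervals are removed using
Bernik--Kleinbock--Margulis \cite{BKM}, in the spirit of \cite{BY,BDY,CSTY}.
\item We deduce that the centred counts are close to martingale differences, so
that boxes of different scales are orthogonal.
\item Many boxes share a scale, and their solutions might occur in clusters. To
exclude this, we transfer the correlation between two boxes of similar shape to
Lebesgue measure. Cauchy--Schwarz lets us ignore the other pairs.
\item We bound the Lebesgue correlation by a sum over greatest common divisors.
\end{enumerate}

The third step needs effective equidistribution on the space of affine lattices,
and we prove what we need. The scheme of a closing lemma, a dimension increment
and a spectral gap is that of Lindenstrauss--Mohammadi--Wang \cite{LMW} and Yang
\cite{Yang}; see also \cite{BFLM,BH}. Our increment is an incidence count, akin
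to the bush argument for the Kakeya problem, and a Kakeya-type model already
appears in \cite{Yang}. The way we use the spectral gap goes back to Venkatesh
\cite{Ven}. In passing from curves to unipotent orbits we follow Shah
\cite{Sh1,Sh2}.

\subsection{Open problems}

\subsubsection{The error term}
One might hope for $O_\eps(\Psi(N)^{1/2+\eps}+1)$. Our method does not give this.

\subsubsection{Monotonicity}
We count lattice points in regions with small boundary, so we cannot dispense
with the monotonicity of $\psi$.

\subsubsection{Affine subspaces}
We do not address the flat case. Which diophantine condition on an affine
subspace ensures the conclusion of Theorem \ref{main}?

\subsection*{Organisation}
Section \ref{framework} reduces Theorem \ref{main} to a deviation estimate on
curves, and \S\ref{rect} sets up the boxes. First moments are computed in
\S\ref{ETP}. Unipotent orbits are studied in \S\ref{unip} and applied to curves
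in \S\ref{CTP}. Correlations are bounded in \S\ref{Leb}, and the pieces are
assembled in \S\ref{finale}.

\subsection*{Notation}
The symbols $\ll$, $\asymp$ and $O(\cdot)$ have their usual meanings. Implied
constants may depend on $k$ and on the curve, but in
\S\S\ref{rect}--\ref{finale} never on $\by$, $\psi$ or $N$. We write $|\cdot|$
for Euclidean norms and for the length of an interval, and $\vol$ for Lebesgue
or Haar measure. The standard basis of $\bR^{k+1}$ is $\be_0,\dots,\be_k$, its
dual basis is $\be_0^*,\dots,\be_k^*$, and $E_{ij}$ are the matrix units. We put
\[
u(\bxi)=1+\sum_{j=1}^k\xi_jE_{j0}\quad(\bxi\in\bR^k),
\qquad u_s=1+sE_{10}\quad(s\in\bR).
\]
For $\bt\in\bR^k$, we put $t_0=t_1+\dots+t_k$, and write $t^+$ and $t^-$ for the
largest and smallest of $t_1,\dots,t_k$.

\section{A general framework}\label{framework}

Let $\mu$ be Lebesgue measure on $I=[0,1]$. A \emph{model curve} is a smooth map
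$\bff$ from a neighbourhood of $I$ to $\bR^k$ such that the Wronskian of each
non-empty subfamily of $f_1',\dots,f_k'$ has no zero in $I$. We shall prove the
following.

\begin{thm}[Deviation estimate]\label{deviation}
There exists $c=c(k)\in(0,1)$ such that, if $\bff$ is a model curve, $\psi$ is
non-increasing and $M=\Psi(N)\ge1$, then
\[
\mu\{x\in I:|\cN(\bff(x);N)-M|>M^{1-c}\}\ll M^{-c},
\]
uniformly in $\by$, $\psi$ and $N$.
\end{thm}

\begin{proof}[Deduction of Theorem \ref{main}]
We begin with a model curve. If $\Psi$ is unbounded, let $N_j$ be least with
$\Psi(N_j)\ge j^{2/c}$. By the first Borel--Cantelli lemma, almost every $x$
satisfies $|\cN(\bff(x);N_j)-\Psi(N_j)|\le\Psi(N_j)^{1-c}$ for large $j$. Both
$\cN$ and $\Psi$ are non-decreasing in $N$, and
$\Psi(N_{j+1})-\Psi(N_j)\ll\Psi(N_j)^{1-c/2}$. This gives the result, with $c/2$
in place of $c$.

If $\Psi$ is bounded, take a large integer $N_0$, and replace $\psi(n)$ by
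$\max\{\psi(n),1/2\}$ for $n\le N_0$. This preserves monotonicity and can only
increase $\cN$, and the new $\Psi(N)$ lies in $[N_0,2N_0]$ for $N\ge N_0$. Hence
$\mu\{x:\cN(\bff(x);N)>4N_0\}\ll N_0^{-c}$. Letting $N\to\infty$ and then
$N_0\to\infty$ shows that $\cN(\bff(x);\cdot)$ is almost always bounded.

Next, suppose a smooth curve $\bff$ is non-degenerate at $x_0$. The Taylor series
of $f_1',\dots,f_k'$ at $x_0$ are linearly independent, so all their subfamilies
have non-zero formal Wronskians. A punctured neighbourhood of $x_0$ is therefore
a countable union of intervals on which $\bff$ is an affinely reparametrised
model curve. The theorem follows for curves.

For higher dimensions we use the customary fibring device, cf.\ \cite{CSTY}. Let
$\mathbf F$ parametrise $\cM$ near $\bx_0\in\bR^d$, and suppose its derivatives
of orders $1,\dots,l$ at $\bx_0$ span $\bR^k$. Put
$\gamma(s)=(s^{w+(l+1)^i})_{1\le i\le d}$, where $w>l(l+1)^d$ is an integer.
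Substituting $\gamma$ turns the monomials of degree at most $l$ into distinct
powers of $s$, with exponents less than $w(l+1)$. By Taylor's theorem,
$s\mapsto\mathbf F(\bx_0+\gamma(s))$ is non-degenerate at $0$. By continuity,
$s\mapsto\mathbf F(\bx+\gamma(s))$ is non-degenerate at $s$ for all $(\bx,s)$ near
$(\bx_0,0)$. The exceptional set $\cE\subset\bR^d$ is Borel, so the case of
curves and Fubini's theorem give $\bx+\gamma(s)\notin\cE$ for almost all such
$(\bx,s)$. Fixing a suitable small $s$, we see that $\cE$ is null near $\bx_0$.
\end{proof}

From now on, $\bff$ is a fixed model curve, and we assume as we may that
$\by\in[0,1)^k$.

\section{Rectangular decomposition}\label{rect}

Put $\bb=(0,\by)$, and consider the affine lattices
\[
\Lambda(\bxi)=u(\bxi)(\bZ^{k+1}-\bb)
=\{(n,n\bxi+\bp-\by):n\in\bZ,\ \bp\in\bZ^k\}.
\]
For $\cS\subset\bR^{k+1}$ and $x\in I$, write
$X_\cS(x)=\#(\Lambda(\bff(x))\cap\cS)$. Let $\cR$ be the region
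\[
1\le v_0<N+1,\qquad 0<|v_1|,\dots,|v_k|\le1/2,\qquad
|v_1\cdots v_k|<\psi(\lfloor v_0\rfloor).
\]
Then $\vol(\cR)=M=\Psi(N)$. As each $f_j$ is strictly monotonic, we have
$X_\cR(x)=\cN(\bff(x);N)$ for all but finitely many $x$.

An \emph{index} is a pair $\bi=(m,\bt)\in\bZ_{\ge0}\times\bZ_{\ge0}^k$. We attach
to it the box
\[
\cB_\bi=\{\bv:2^m\le v_0\le2^{m+1},\ |v_j|\le2^{1-t_j}\ (1\le j\le k)\}
\]
and the quantities
\[
V_\bi=2^{m-t_0},\qquad\rho_\bi=2^{-m-t^+},\qquad
D_\bi=\diag(2^{-m},2^{t_1},\dots,2^{t_k}).
\]
The region $\cR$ is the disjoint union of the \emph{pieces}
\[
\cR_\bi=\{\bv\in\cR:2^m\le v_0<2^{m+1},\
2^{-t_j-1}<|v_j|\le2^{-t_j}\ (1\le j\le k)\},
\]
where $\bi$ runs through
\[
\cI=\{(m,\bt):2^m\le N,\ \bt\in\bN^k,\ 2^{-t_0-k}<\psi(2^m)\}.
\]

\begin{lem}\label{pieces}
\begin{enumerate}
\item[(a)] If $\cS=\cB_\bi$ or $\cS=\cR_\bi$, and $0<\eps\le1$, then the
$\eps$-neighbourhood of the boundary of $D_\bi\cS$ has volume $O(\eps)$.
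\item[(b)] We have $\sum_{\bi\in\cI}V_\bi\ll M$.
\item[(c)] Fix $m$, and let $A\le2^m$ be an integer power of two. The pieces
$\cR_{(m,\bt)}$ with $V_{(m,\bt)}<A$ are covered by the boxes $\cB_{(m,\bt')}$ with
$V_{(m,\bt')}=A$, of which there are $O((1+m+|\log A|)^{k-1})$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) This is clear for $\cB_\bi$. As $\psi$ is non-increasing, the part of
$D_\bi\cR_\bi$ in an orthant is, after reflections, a subset of
$[1,2)\times(1/2,1]^k$ that is closed under decreasing coordinates within this
box. Split an $\eps$-grid of cubes into $O(\eps^{-k})$ chains in the direction
$(1,\dots,1)$. The boundary of the subset relative to the box meets $O(1)$ cubes
of each chain, and the claim follows.

(b) Fix $m$. For $(m,\bt)\in\cI$, the sets
$\{2^{-t_j-2}<|v_j|\le2^{-t_j-1}\ (1\le j\le k)\}\subset\bR^k$ are disjoint, and
on them $|v_1\cdots v_k|<\psi(2^m)$. The contribution from $m$ is therefore
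$O(2^m\lam(A^\times_{2^m}))$. Sum over $m$, noting that $\lam(A_n^\times)$ is
non-increasing.

(c) Decrease the coordinates of $\bt$ until their sum is $m-\log_2A$.
\end{proof}

\section{A local expectation transference principle}\label{ETP}

Put $\alpha=1/((k+1)(2k-1))$. As $I$ is compact, the following is a case of
\cite[Theorem 1.4]{BKM}.

\begin{thm}[Bernik--Kleinbock--Margulis, 2001]\label{BKMthm}
Let $0<\del\le1$, $K>0$ and $T_1,\dots,T_k\ge1$. The set of $x\in I$ for which
\[
\|\bq\cdot\bff(x)\|<\del,\qquad|\bq\cdot\bff'(x)|<K,\qquad
|q_j|<T_j\quad(1\le j\le k)
\]
has a non-zero solution $\bq\in\bZ^k$ has measure
$O\bigl((\del+\del KT_1\cdots T_k/\max_jT_j)^\alpha\bigr)$.
\end{thm}

\begin{prop}[Local first moments]\label{local}
Let $\bi=(m,\bt)$ be an index, and write $V=V_\bi$, $\rho=\rho_\bi$. Let $L$ be
sufficiently large, let $S\ge1$, and assume that $L\le2^m$ and $LS^2\rho\le1$.
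There is a set $\cE\subset I$ with
\[
\mu(\cE)\ll\left(\frac L{2^m}+\frac{L^{k+1}}{SV}\right)^\alpha
\]
such that the following hold for $\cS\in\{\cB_\bi,\cR_\bi\}$.
\begin{enumerate}
\item[(a)] If $S=1$ and $x\in I\setminus\cE$, then $X_\cS(x)=\vol(\cS)+O(V/L)$.
\item[(b)] Let $J\subset I$ be an interval of length $S\rho$ that is not contained
in $\cE$. Then $X_\cS\ll SV$ on $J$, and
\[
\frac1{|J|}\int_JX_\cS\d\mu=\vol(\cS)+O(V/L),
\]
\[
\frac1{|J|}\int_J\ \sup_{|x'-x|\le\rho/L}|X_\cS(x')-X_\cS(x)|\d x\ll V/L.
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cE$ be the set in Theorem \ref{BKMthm} with $\del=L2^{-m}$, $K=L2^{t^+}/S$
and $T_j=L2^{t_j}$. Its measure is as claimed. Fix $x\notin\cE$, and put
$\beta_j=2^{t_j-t^+}f_j'(x)$. As $|\bbet|\asymp1$, there is a bounded
$z'\in\SL_k(\bR)$ taking $\bbet$ to $(1,0,\dots,0)$. With $z=\diag(1,z')$, we have
$zu(s\bbet)z^{-1}=u_s$. Put $\Lambda'=zD_\bi\Lambda(\bff(x))$ and
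$\cS'=zD_\bi\cS$. Then $\Lambda'$ has covolume $1/V$, and $\vol(\cS)=V\vol(\cS')$.

The dual of the lattice $\diag(1,1/S,1,\dots,1)zD_\bi u(\bff(x))\bZ^{k+1}$
consists of the vectors
\[
\bigl(2^m(q_0-\bq\cdot\bff(x)),S\eta_1,\eta_2,\dots,\eta_k\bigr)
\qquad((q_0,\bq)\in\bZ^{k+1}),
\]
where $(\eta_j)_j=(2^{-t_j}q_j)_j(z')^{-1}$, and so
$\eta_1=2^{-t^+}\bq\cdot\bff'(x)$. Since $x\notin\cE$ and $2^m\ge L$, the non-zero
ones have length $\gg L$. By Mahler's transference theorem, the lattice itself
has a basis of vectors of length $O(1/L)$. Hence $\bR^{k+1}$ is tiled by the sets
$\bv+\cF$ with $\bv\in\Lambda'$, where every $\mathbf h\in\cF$ satisfies
\[
h_1\ll S/L,\qquad h_j\ll1/L\quad(j\ne1).
\]
Part (a) now follows from Lemma \ref{pieces}(a).

For (b), take $x\in J\setminus\cE$, and write $J=x+\rho J'$. By Taylor's theorem,
\begin{equation}\label{shear}
zD_\bi\Lambda(\bff(x+\rho s))=(1+O(1/L))u_s\Lambda'\qquad(|s|\le2S).
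\end{equation}
Thus the points counted by $X_\cS$ on $J$ come from points of $\Lambda'$ with
$v_1\ll S$ and $v_j\ll1$ for $j\ne1$. By the tiling, there are $O(SV)$ of these.

Let $\cA,\cA'$ be bounded Borel subsets of $\{1/2\le v_0\le3\}$ such that $\cA'$
contains the $C/L$-neighbourhood of $\cA$, for a large constant $C$. If
$s\ll S$, $\mathbf h\in\pm\cF$ and $u_s\bv\in\cA$, then
$u_{s'}(\bv+\mathbf h)\in\cA'$, where
\[
s'=\frac{sv_0-h_1}{v_0+h_0}=s+O(S/L),\qquad
\frac{\mathrm ds'}{\mathrm ds}=1+O(1/L).
\]
We integrate over $s$ and $\mathbf h$, and sum over $\Lambda'$. Using the
implication once in each direction, with $J'$ lengthened or shortened by
$O(S/L)$, gives
\begin{align*}
\frac1S\int_{J'}\#(u_s\Lambda'\cap\cA)\d s&\le(1+O(1/L))V\vol(\cA'),\\
\frac1S\int_{J'}\#(u_s\Lambda'\cap\cA')\d s&\ge(1-O(1/L))V\vol(\cA).
\end{align*}
Apply these to inner and outer $O(1/L)$-approximations of $\cS'$. With
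\eqref{shear} and Lemma \ref{pieces}(a), this yields the mean of $X_\cS$. At
$x+\rho s$, the supremum in (b) is at most the number of points of $u_s\Lambda'$
within $O(1/L)$ of the boundary of $\cS'$, so the first inequality also gives
the final assertion.
\end{proof}

\section{Unipotent orbits}\label{unip}

This section is independent of the previous two, and its auxiliary notation is
local. Let $G=\SL_{k+1}(\bR)$ and $\tilde G=G\ltimes\bR^{k+1}$. We realise
$\tilde G$ as the group of matrices in $\SL_{k+2}(\bR)$, indexed by
$0,\dots,k+1$, whose last row is $(0,\dots,0,1)$. Let $\sG$ be $G$ or $\tilde G$,
with Lie algebra $\mathfrak g$, and put $\Gamma=\sG(\bZ)$ and $\cX=\sG/\Gamma$.
The group $\sG$ is connected, perfect and unimodular, and the conjugates of
$E:=E_{10}$ span $\mathfrak g$. Fix a right-invariant Riemannian metric on $\sG$.
For a function $F$ on a quotient of $\sG$, let $\|F\|_{\rm Lip}$ be the sum of
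$\sup|F|$ and the Lipschitz constant. A vector is \emph{invariant} if it is fixed
by $\sG$.

\begin{thm}\label{equi}
There are a representation $\cW$ of $\sG$ defined over $\bQ$, a lattice
$\cW_\bZ\subset\cW_\bQ$ and a constant $C_0$, depending only on $\sG$, such that
for each $d\in\bN$ the following holds with some $c=c(k,d)>0$. Let $T\ge2$, let
$J$ be a bounded interval, and let $g:J\to\sG$ be a polynomial map of degree at
most $d$ such that
\begin{equation}\label{expanding}
\sup_{x\in J}|g(x)w|\ge T^{C_0}\qquad\text{for all non-invariant }w\in\cW_\bZ.
\end{equation}
Let $\Gamma'\le\Gamma$ have index at most $T^c$, with $\Gamma'=\Gamma$ if
$\sG=\tilde G$. Then, for Lipschitz $F:\sG/\Gamma'\to\bR$,
\[
\frac1{T|J|}\int_J\int_0^TF(u_sg(x)\Gamma')\d s\d x
=\int_{\sG/\Gamma'}F+O_{k,d}(T^{-c}\|F\|_{\rm Lip}),
\]
the last integral being against the invariant probability measure.
\end{thm}

In this section, constants may depend on $k$ and $d$, and we assume that $T$ is
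large. Put $a(\ome)=\diag(\ome^{-1},\ome,1,\dots,1)$. For $1\le\ome\le T^{1/4}$,
let $\nu_\ome$ be the law of $a(\ome)^{-1}u_sg(x)\Gamma$, with $(x,s)$ uniform in
$J\times[0,T]$. We write $\nu$ for any one of these measures. They are almost
invariant:
\begin{equation}\label{inv}
|\nu(u_s\cA)-\nu(\cA)|\le|s|T^{-1/2}.
\end{equation}
Applying Cauchy--Schwarz to $y\mapsto\int_0^S1_\cA(u_sy)\d s$, we deduce that
\begin{equation}\label{returns}
\frac1S\int_{-S}^S\nu(\cA\cap u_{-s}\cA)\d s\ge\nu(\cA)^2-O(ST^{-1/2}).
\end{equation}

\subsection{A closing lemma}

Let $\cV_0\subset\mathrm{End}(\mathfrak g)$ be the span of the operators
$p(g)=\Ad(g^{-1})$, with $\sG$ acting by $h\cdot p(g)=p(hg)$. Its integer points
form a $\Gamma$-stable lattice $\cV_{0,\bZ}$ containing $p(1)$. Let $\cV$ be the
direct sum of the standard representation of $G$, pulled back to $\sG$, and the
quotient of the exterior algebra $\bigwedge\cV_0$ by its invariant vectors. Since
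$\sG$ is perfect, $\cV$ has no non-zero invariant vector. Let $\cV_\bZ$ be the
image of $\bZ^{k+1}\oplus\bigwedge\cV_{0,\bZ}$, and take $\cW=\bigwedge\cV$ and
$\cW_\bZ=\bigwedge\cV_\bZ$.

We use quantitative non-divergence in the following form
\cite[Proposition 3.2 and Theorem 5.2]{KM}. Let $h:J\to\mathrm{GL}(\cV)$ be a
polynomial map such that $\sup_J|h(x)(v_1\wedge\dots\wedge v_j)|\ge1$ whenever
$v_1,\dots,v_j\in\cV_\bZ$ are linearly independent. Then $h(x)\cV_\bZ$ has a
non-zero vector shorter than $\eps$ for a proportion $O(\eps^{\alpha'})$ of
$x\in J$, where $\alpha'>0$ and the constant depend only on $\cV_\bZ$ and the
degree.

\begin{lem}\label{generic}
If $C_0$ is large enough in terms of $k$, then there exists $\kappa>0$ such that
the following holds for $1\le R\le T$. Outside a set of $\nu$-measure
$O(R^{-\kappa})$, each point $g\Gamma$ has a representative of norm at most $R$,
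and
\begin{equation}\label{dioph}
|v|+R|Ev|>R^\kappa\qquad(0\ne v\in g\cV_\bZ).
\end{equation}
\end{lem}

\begin{proof}
Let $\Theta$ be the positive operator on $\cV$ with
$|\Theta v|^2=|v|^2+R^2|Ev|^2$, and let $\kappa_0=1/(4\dim\cV)$. We may assume
that $R$ is large. Fix $s\in[0,T]$, and put
\[
h(x)=R^{-2\kappa_0}\Theta\,a(\ome)^{-1}u_sg(x).
\]
Let $w=v_1\wedge\dots\wedge v_j$ be as above. If $w$ is not invariant, then
$\sup_J|h(x)w|\ge T^{C_0-O_k(1)}\ge1$. If $w$ is invariant, then the $v_i$ span a
subrepresentation, on which $E$ is non-zero because its conjugates span
$\mathfrak g$. There $[E,E_{01}]$ has an eigenvalue at least $1$, so $E$ has norm
$\gg1$. Thus $|h(x)w|\gg R^{1-2j\kappa_0}\ge R^{1/2}$.

Non-divergence with $\eps=R^{-\kappa_0}$ now gives \eqref{dioph}. In particular,
if $R'\le T$ is large then, outside measure $O(R'^{-\kappa})$, the linear part of
$g\bZ^{k+1}$ has no non-zero vector shorter than $1/R'$. By reduction theory, the
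point then has a representative of norm $R'^{O(1)}$. Take $R'$ to be a small
power of $R$, and decrease $\kappa$.
\end{proof}

\begin{lem}[Closing lemma]\label{closing}
There exists $C$ such that the following holds if $R$ is large and $R^C\le T$.
Let $\ell$ be a linear form on $\mathfrak g$ of norm $1$. Call $g\in\sG$
\emph{marked} if $|g|\le R$ and $|\ell(g^{-1}Eg)|\le R^{-C}$. Then the set
$\cA\subset\cX$ of points with a marked representative has $\nu(\cA)\le1/R$.
\end{lem}

\begin{proof}
Suppose $\nu(\cA)>1/R$. To $y=g\Gamma$ we attach the lattice $g\cV_{0,\bZ}$. Its
covolume does not depend on $y$, and it contains $p(g')$ for every representative
$g'$ of $y$. For $y\in\cA$, define
\[
\Sigma_S(y)=\operatorname{span}\{p(u_{-s}g):|s|\le S,\
g\text{ is a marked representative of }u_sy\}.
\]
This is non-zero, increases with $S$, and is spanned by lattice vectors of norm
$(RS)^{O(1)}$. Put $S_j=R^{b^j}$, where $b$ is a large constant. By the
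pigeonhole principle, there are $0\le j<\dim\cV_0$, an integer $e$, and a set
$\cA'\subset\cA$ of measure $\gg1/R$, on which
\[
\dim\Sigma_{S_j}(y)=\dim\Sigma_{S_{j+1}}(y)=e.
\]
By \eqref{returns}, for a set of $y\in\cA'$ of measure $\gg R^{-2}$, we have
$u_sy\in\cA'$ for a proportion at least $R^{-3}$ of $s\in[-S_{j+1}/2,S_{j+1}/2]$.
As $b$ is large, Lemma \ref{generic} lets us fix such a $y$ that also satisfies
\eqref{dioph} with $S_{j+1}$ in place of $R$.

For these $s$ we have
$u_{-s}\Sigma_{S_j}(u_sy)\subset\Sigma_{S_{j+1}}(y)=\Sigma_{S_j}(y)$, and equality
holds by comparing dimensions. Let $w$ be the exterior product of a lattice basis
of $\Sigma_{S_j}(y)$. Then $u_sw$ is the corresponding vector for
$\Sigma_{S_j}(u_sy)$, so $|u_sw|\le S_j^{O(1)}$. Since $u_sw$ is a polynomial in
$s$ of bounded degree, Lagrange interpolation gives
\[
|w|+S_{j+1}|Ew|\le S_j^{O(1)},
\]
with an exponent independent of $b$. By \eqref{dioph}, the image of $w$ in $\cV$
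vanishes. Thus $w$ is invariant, and $\Sigma_{S_j}(y)$ is a subrepresentation. It
contains some $p(g)$, so it is $\cV_0$.

Consider the linear form $Z\mapsto\ell(Z(E))$ on $\cV_0$. Its norm is $\gg1$,
since the conjugates of $E$ span $\mathfrak g$. Its value at $p(u_{-s}g)$ is
$\ell(g^{-1}Eg)$. It is therefore at most $R^{-C}$ in modulus on a spanning set of
lattice vectors of norm $R^{O_b(1)}$. For large $C$, this contradicts Cramer's
rule.
\end{proof}

Given $g_0\in\sG$, write $\nu^\sharp$ for the lift of $\nu$ to $\sG$ under the
covering map $g\mapsto gg_0\Gamma$. On a fixed bounded set, this map has
multiplicity $\ll|g_0|^{O(1)}$. The same bound therefore holds for the
$\nu^\sharp$-measure of the set, and \eqref{inv} holds there for $\nu^\sharp$ up
to this factor. Let $\Omega$ be a fixed bounded neighbourhood of the identity, and
put
\[
Y(g)=g^{-1}E_{01}g.
\]

\begin{cor}\label{nonconc}
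For each $A\ge1$ there exists $C$ such that, if $K$ is large, $K^C\le T$,
$|g_0|\le K$, and $\ell$ is a linear form on $\mathfrak g$ of norm $1$, then
\[
\nu^\sharp\{g\in\Omega:|\ell(Y(g))|\le K^{-C}\}\le K^{-A}.
\]
\end{cor}

\begin{proof}
Suppose not. By almost invariance and Fubini's theorem, there is a bounded set of
$g$, of measure at least $K^{-O_A(1)}$, for which $|\ell(Y(u_sg))|\le K^{-C}$ on
a set of $s\in[0,1]$ of measure at least $K^{-O_A(1)}$. Now $\ell(Y(u_sg))$ is a
polynomial in $s$ of degree at most two, whose coefficient of $s^2$ is
$-\ell(g^{-1}Eg)$. Hence $|\ell(g^{-1}Eg)|\le K^{O_A(1)-C}$. For large $C$ this
contradicts Lemma \ref{closing}, applied with $R=K^{O_A(1)}$ to the normalisation
of $\ell\circ\Ad(g_0)$ and the representatives $gg_0$.
\end{proof}

\subsection{A dimension increment}

Say that the entry $(i,j)$ has \emph{weight} $e$ if
$\Ad(a(\ome))E_{ij}=\ome^eE_{ij}$. Thus $(1,0)$ has weight $2$, $(0,1)$ has weight
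$-2$, and the other weights lie in $\{-1,0,1\}$. Let $\sQ$ be the subgroup of $\sG$
on which the entries of positive weight vanish, and let $D$ be its codimension. It
is the stabiliser of the lines $\bR\be_0$ and $\bR\be_1^*$, so it normalises
$\bR E_{01}$. Let $\sL$ be the subgroup on which the entries of weight $\pm1$
vanish. It is the stabiliser of the planes $\langle\be_0,\be_1\rangle$ and
$\langle\be_0^*,\be_1^*\rangle$. On a bounded set, the distance to either subgroup
is comparable to the size of the entries that should vanish. Put
\[
\sQ_\del=\{g\in\sG:\dist(g,1)\le1,\ \dist(g,\sQ)\le\del\},
\]
and define $\sL_\del$ likewise. A bounded set within $O(\del)$ of $\sQ$ is covered
by $O(1)$ right translates of $\sQ_\del$. A \emph{$\del$-slab} is a set
$\sQ_\del y$ with $y\in\cX$.

\begin{lem}\label{renorm}
If $\cS\subset\sG$ is bounded and lies within $O(\del)$ of $\sL$, then
$a(\del)\cS$ is covered by $O(\del^{-2})$ right translates of $\sQ_{\del^2}$.
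\end{lem}

\begin{proof}
After splitting $\cS$ into $O(1)$ parts and translating these on the right by
elements of $\sL$, we may assume that $\cS$ is close to the identity. Given
$g\in\cS$, choose $\sig\in\del^2\bZ\cap[-1,1]$ so that the $(0,1)$ entry of
$g'=g(1-\sig E_{01})$ is $O(\del^2)$. The entries of $g'$ of weight $\pm1$ are
$O(\del)$. Hence $a(\del)g'a(\del)^{-1}$ is bounded, and its entries of positive
weight are $O(\del^2)$. There are $O(\del^{-2})$ choices for $\sig$.
\end{proof}

Let $\cP(\beta)$ be the following statement: there exists $c=c(k,d,\beta)>0$ such
that, if $1\le\ome\le T^c$ and $T^{-c}\le\del\le c$, then any union of at most
$\del^{-\beta}$ many $\del$-slabs has $\nu_\ome$-measure at most $\del^c$.

\begin{prop}\label{increment}
The statement $\cP(\beta)$ holds for all $\beta<D$.
\end{prop}

\begin{proof}
The statement $\cP(-1)$ is trivial, as the union is then empty. Fix $\beta_*<D$,
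and let $\eps>0$ be small in terms of $k,d,\beta_*$. It suffices to deduce
$\cP(\beta+\eps)$ from $\cP(\beta)$ when $-1\le\beta\le\beta_*$. Let $c'$ be very
small in terms of $\eps$ and the constant $c$ in $\cP(\beta)$. Suppose, for a
contradiction, that $\ome\le T^{c'}$, that $T^{-c'}\le\del\le c'$, and that a
union $\cB$ of at most $\del^{-\beta-\eps}$ many $\del$-slabs has
$\nu(\cB)>\del^{c'}$, where $\nu=\nu_\ome$. Put
\[
K=\del^{-\eps},\qquad\del_1=K^6\del,\qquad\gamma=2\beta-2-\eps.
\]
Then $K$ is large, and the errors from \eqref{inv} are negligible. Exponents
written as $O(1)$ will not depend on $\eps$.

\smallskip
\emph{Step 1: localisation.}
Call $y\in\cX$ \emph{heavy} if $\nu(\sL_{\del_1}y)>\del_1^\gamma$. A maximal
family of heavy points $y_i$ for which the sets $\sL_{\del_1}y_i$ are disjoint
has at most $\del_1^{-\gamma}$ members, and the sets
$\sL_{\del_1}^{-1}\sL_{\del_1}y_i$ cover the heavy points. By Lemma \ref{renorm},
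the image of the heavy set under $a(\del_1)$ is covered by
$O(\del_1^{\eps-2\beta})$ many $\del_1^2$-slabs. Applying $\cP(\beta)$ to
$\nu_{\ome/\del_1}$, we find that the heavy set has $\nu$-measure at most
$\del_1^{2c}\le\del^{c'}/4$.

Take $\Omega=\Omega_\sQ\exp(\Omega_+)$, where $\Omega_\sQ$ is a small
neighbourhood of $1$ in $\sQ$, and $\Omega_+$ is a small cube about $0$ in the
positive weight part of $\mathfrak g$. Dividing $\Omega_+$ into cubes of side
$\asymp\del$ divides $\Omega$ into \emph{cells} $\Omega_i$ of volume
$\asymp\del^D$. If $g,g'$ lie in the same cell then $g'g^{-1}$ is within $O(\del)$
of $\sQ$. Conversely, a right translate of $\sQ_\del$ meets $O(1)$ cells.

Apply Lemma \ref{generic} with $R$ a small fixed power of $K$, and cover
$\{g:|g|\le R\}$ by $R^{O(1)}$ right translates of $\Omega$. We obtain $g_0$ with
$|g_0|\le K$ such that $g\mapsto gg_0\Gamma$ has multiplicity at most $K$ on a
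large fixed ball, and such that
\[
A=\{g\in\Omega:gg_0\Gamma\text{ lies in }\cB\text{ and is not heavy}\}
\]
has $\nu^\sharp(A)\ge2/K$. The set $A$ meets $O(K^2\del^{-\beta})$ cells. Write
$A_i=A\cap\Omega_i$, and delete from $A$ each $A_i$ of measure less than
$K^{-4}\del^\beta$. Now
\begin{equation}\label{cells}
\nu^\sharp(A)\ge1/K,\qquad
\nu^\sharp(A_i)\ge K^{-4}\del^\beta\quad\text{if }A_i\ne\emptyset.
\end{equation}
For a large constant $C'$, put
\[
\cC=\{hg:g\in A,\ \dist(h,1)<C',\ \dist(h,\sQ)<C'\del\}.
\]
This contains each cell that meets $A$, and
\begin{equation}\label{Csmall}
0<\vol(\cC)\ll K^2\del^{D-\beta}.
\end{equation}
We shall show that $\cC$ overlaps so many of its right translates that it cannot
be this small.

\smallskip
\emph{Step 2: triples on an orbit.}
By the argument giving \eqref{returns}, the set
\[
\Sigma=\{(g,s)\in A\times[-1,1]:u_sg\in A\}
\]
has measure $\gg K^{-3}$ with respect to $\mathrm d\nu^\sharp\,\mathrm ds$. Let
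$r\in(0,1/2]$ be a parameter, to be chosen in Step 4; until then, no constant or
exponent depends on it. Partition $\{s:K^{-5}\le|s|\le1\}$ into intervals of
length between $rK^{-10}/2$ and $rK^{-10}$. Let $\Sigma'$ comprise those
$(g,s)\in\Sigma$ with $|s|\ge K^{-5}$ for which $\{s':(g,s')\in\Sigma\}$ has
density at least $K^{-5}$ in the interval containing $s$. As $\nu^\sharp(A)\le K$,
we have discarded measure $O(K^{-4})$, so $\Sigma'$ has measure $\gg K^{-3}$.

Let $(g,s)\in\Sigma'$, and let $s'$ lie in the same interval as $s$, with
$(g,s')\in\Sigma$. Then $\sig=1/s'-1/s$ lies in $[-r,r]$, and a calculation in
$\SL_2$ gives
\[
u_sg\,(1+\sig Y(g))=u_s(1+\sig E_{01})g=q\,u_{s'}g
\]
for some bounded $q\in\sQ$. Since $|\mathrm d\sig/\mathrm ds'|\ge1$, these values
of $\sig$ have measure at least $rK^{-15}/2$.

Call $(i,j)$ \emph{good} if some $(g,s)\in\Sigma'$ has $g\in A_i$ and
$u_sg\in A_j$. For any $g^*\in A_i$, we have $Y(g)=\chi Y(g^*)+O(\del)$ with
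$1/2\le\chi\le2$, because $\sQ$ normalises $\bR E_{01}$. For any $h\in\Omega_j$,
the element $h(u_sg)^{-1}$ is within $O(\del)$ of $\sQ$. Consequently, if $(i,j)$
is good, $g^*\in A_i$ and $h\in\Omega_j$, then
\begin{equation}\label{rich}
h(1+\sig Y(g^*))\in\cC\quad\text{for a proportion }\gg K^{-15}
\text{ of }\sig\in[-2r,2r].
\end{equation}

\smallskip
\emph{Step 3: many pairs are good.}
Suppose $(g,s)$ and $(g',s')$ in $\Sigma'$ give the same pair $(i,j)$, and put
$h=g'g^{-1}$. Both $h$ and $u_{s'}hu_{-s}$ are within $O(\del)$ of $\sQ$. So, up
to errors of $O(\del)$,
\begin{align*}
h\be_0&\in\bR\be_0,&h(\be_0-s\be_1)&\in\bR(\be_0-s'\be_1),\\
\be_1^*h&\in\bR\be_1^*,&(\be_1^*+s'\be_0^*)h&\in\bR(\be_1^*+s\be_0^*).
\end{align*}
As $|s|,|s'|\ge K^{-5}$, it follows that $h$ is within $O(K^5\del)$ of $\sL$.

Fix $(g,s)$, and consider the set of possible $g'$. It lies in one cell, so it
has $\gg1/\del$ disjoint left translates by small elements $u_\sig$. They all lie
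in $\sL_{\del_1}g$, which has $\nu^\sharp$-measure at most $K\del_1^\gamma$ because
$gg_0\Gamma$ is not heavy. The possible $g'$ therefore have measure
$O(K\del\del_1^\gamma)$. Given $g'$, the number $s'$ is confined to an interval of
length $O(\del)$. Thus each good pair accounts for a part of $\Sigma'$ of measure
\[
O(K\del^2\del_1^\gamma)\le K^{O(1)}\del^{2\beta},
\]
and there are at least $K^{-O(1)}\del^{-2\beta}$ good pairs.

\smallskip
\emph{Step 4: growth.}
Let $\vartheta$ be the law of $1+\sig Y(g)\in\sG$, where $g$ is drawn from $A$
according to $\nu^\sharp$, normalised, and $\sig$ is independent and uniform in
$[-2r,2r]$. As $Y(g)^2=0$, the measure $\vartheta$ is symmetric. The operator
$P\phi(h)=\int\phi(hh')\d\vartheta(h')$ is therefore self-adjoint on $L^2(\sG)$.
By Step 3, \eqref{cells}, \eqref{rich} and \eqref{Csmall},
\[
\langle P1_\cC,1_\cC\rangle\ge K^{-O(1)}\del^{-2\beta}\del^\beta\del^D
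\ge K^{-C_1}\vol(\cC),
\]
where $C_1$ depends on neither $\eps$ nor $r$. Put $l=\dim\sG$. Jensen's
inequality for the spectral measure of $1_\cC$ gives
\begin{equation}\label{power}
\langle P^{2l}1_\cC,1_\cC\rangle\ge K^{-2lC_1}\vol(\cC).
\end{equation}

Draw $g_1,\dots,g_l$ independently from $A$, and apply Corollary \ref{nonconc} at
each stage to a linear form vanishing on the previous $Y(g_i)$. We obtain $C_2$,
independent of $\eps$ and $r$, such that
\[
|\det(Y(g_1),\dots,Y(g_l))|\ge K^{-C_2}
\]
except with probability at most $K^{-2lC_1}/2$. Choose $r=K^{-C_2-1}$. When the
determinant is this large, the map
\[
(\sig_1,\dots,\sig_l)\mapsto(1+\sig_1Y(g_1))\cdots(1+\sig_lY(g_l))
\]
is injective on $[-2r,2r]^l$ with Jacobian $\gg K^{-C_2}$. Indeed, its derivative
varies by $O(r)$, and has least singular value $\gg K^{-C_2}$ at the origin.
Hence $\vartheta^{*l}$, and so also $\vartheta^{*2l}$, is the sum of a measure of
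density at most $K^{O(1)}$ and a measure of mass at most $K^{-2lC_1}/2$.
Inserting this into \eqref{power} yields
\[
\tfrac12K^{-2lC_1}\vol(\cC)\le K^{O(1)}\vol(\cC)^2.
\]
With \eqref{Csmall}, we get $\del^{D-\beta_*}\ge\del^{O(\eps)}$, which is false
when $\eps$ is small.
\end{proof}

\subsection{Proof of Theorem \ref{equi}}

Assume that $\int F=0$ and $\|F\|_{\rm Lip}\le1$, and define $\nu_\ome$ on
$\sG/\Gamma'$ by the same formula as before. Since $k+1\ge3$, matrix coefficients
of smooth vectors decay at a polynomial rate that is uniform over all unitary
representations of $G$ without fixed vectors; see \cite{Oh}. The group $G$ acts
ergodically on $\sG/\Gamma'$. Mollifying $F$ along $G$, we therefore obtain
\[
\int_{\sG/\Gamma'}F(u_sy)F(y)\d y\ll(1+|s|)^{-10\eta}
\]
for some $\eta=\eta(k)\in(0,1/20)$, uniformly in $\Gamma'$. Let $c_1$ be the
constant in $\cP(D-\eta/2)$. Put $\del=T^{-c_1}$, $\ome=\del^{-1/2}$,
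$R=\del^{-1/10}$ and
\[
\phi(y)=\frac1R\int_0^RF(u_sa(\ome)y)\d s.
\]
Then $\int\phi^2\ll\del^\eta$, and $\nu_1(F)=\nu_\ome(\phi)+O(R/T)$.

Let $r=\del^{\eta'}$, with $\eta'>0$ small in terms of $k$ and $\eta$, and take $c$
so small that $[\Gamma:\Gamma']\le1/r$. Let $\cS$ be the set of products $qh$ with
$q\in\sQ$, $\dist(q,1)\le r$ and $\dist(h,1)\le\del$. By considering weights, we
see that $a(\ome)\cS a(\ome)^{-1}$ consists of elements
$(1+O(\del^{1/2}))zu_\sig$, where $\sig\ll1$, and $z=1+O(r)$ commutes with
$a(\ome)$. As $u_sz=zu_{\chi s}$ with $\chi=1+O(r)$,
\[
\phi(hy)-\phi(y)\ll R^2\del^{1/2}+r+1/R\ll r\qquad(h\in\cS).
\]

Call $y\in\cX$ \emph{bad} if it has a representative of norm at most $1/r$, and a
lift to $\sG/\Gamma'$ at which $|\phi|>r^{1/2}$. Then $\cS y$ has Haar measure
$\gg r^{O(1)}\del^D$, and lies in the projection of $\{|\phi|>r^{1/2}/2\}$. This
projection has measure $O(\del^\eta r^{-2})$. A maximal disjoint family of such
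sets $\cS y$ therefore has $O(r^{-O(1)}\del^{\eta-D})$ members, and the
corresponding sets $\cS^{-1}\cS y$ cover the bad points. So the bad points are
covered by at most $\del^{\eta/2-D}$ many $\del$-slabs. Proposition
\ref{increment} and Lemma \ref{generic} now give
\[
\nu_\ome(\phi)\ll r^{1/2}+r^\kappa+\del^{c_1},
\]
which proves the theorem. \qed

\section{A correlation transference principle}\label{CTP}

For $\bt\in\bR_{\ge0}^k$, put $a_\bt=\diag(2^{-t_0},2^{t_1},\dots,2^{t_k})$. We
identify $\tilde G/\tilde G(\bZ)$ with the space of affine lattices of covolume
$1$, and write $\tau_\bv\in\tilde G$ for translation by $\bv$. The goal of this
section is the following theorem.

\begin{thm}\label{transfer}
There exists $c=c(k)>0$ such that, for $\bt\in\bR_{\ge0}^k$ and Lipschitz $F$ on
$\tilde G/\tilde G(\bZ)$,
\[
\int_IF(a_\bt\Lambda(\bff(x)))\d x
=\int F(a_\bt\Lambda(\bxi))\d\lam(\bxi)+O(2^{-ct^-}\|F\|_{\rm Lip}).
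\]
\end{thm}

For $\by=\bzero$, a qualitative form for analytic curves is due to Shah
\cite{Sh2}, and the case $k=2$ is essentially \cite[Theorem 2]{DJ}. Permuting
coordinates preserves the class of model curves, so we assume in this section
that $t_1\ge\dots\ge t_k\ge0$.

\subsection{Expansion of vectors}

Put $H_j=E_{jj}-E_{00}$ and $H_\bt=\sum_{j=1}^kt_jH_j$, so that
$a_\bt=2^{H_\bt}$. For a finite-dimensional representation $\cW$ of $G$, let
$\cW^+$ be the space of vectors fixed by every $u(\bxi)$. Let $\cW_{\le0}(\bt)$ and
$\cW_{>0}(\bt)$ be the sums of the eigenspaces of $H_\bt$ with non-positive and
positive eigenvalues, respectively. We choose norms for which the weight spaces
are orthogonal. The next lemma is a form of Shah's basic lemmas \cite{Sh1,Sh2},
and we include a proof.

\begin{lem}\label{basic}
Let $t_1>0$, and let $\gamma(s)=(\pm s,\pm s^2,\dots,\pm s^k)$ with fixed signs.
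If $u(\gamma(s))w\in\cW_{\le0}(\bt)$ for all $s\in[0,1]$, then $w\in\cW^+$.
\end{lem}

\begin{proof}
Identify $\bR^k$ with $\langle\be_1,\dots,\be_k\rangle$. For a vector $v$ and a
covector $\zeta$ on this space, put $E_v=\sum_jv_jE_{j0}$ and
$H_{v,\zeta}=v\otimes\zeta-\zeta(v)E_{00}$. If $\zeta(v)=1$, then these belong to
an $\mathfrak{sl}_2$-triple, whose third member is $\sum_j\zeta_jE_{0j}$. Put
$A_i=H_1+\dots+H_i$ and $\phi(s)=u(\gamma(s))w$, and suppose $w\ne0$. Let $e$ be
the largest eigenvalue of $A_k$ occurring in some $\phi(s)$, and let $\phi_e(s)$ be
the corresponding component. Fix $s$, and call $\gamma(s')-\gamma(s)$ a
\emph{chord} if $s'\in[0,1]\setminus\{s\}$.

We claim that if $v$ is a chord and $\zeta(v)=1$, then $\phi_e(s)$ has only
non-negative weights for $H=H_{v,\zeta}$. The element $A_k-(k+1)H/2$ commutes with
the triple. If the claim failed, then projecting $\phi(s)$ to one of its
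eigenspaces would give $w'\ne0$ such that $w'$ and $\exp(E_v)w'$ both have only
negative $H$-weights, by the maximality of $e$. This is impossible, since a
non-zero binary form cannot have two roots each of multiplicity exceeding half
its degree.

Choose chords $v_1,\dots,v_k$ from distinct values of $s'$. By Vandermonde's
formula, there is a lower unitriangular matrix taking
$\langle\be_1,\dots,\be_i\rangle$ to $\langle v_1,\dots,v_i\rangle$ for every $i$.
It preserves $\cW_{\le0}(\bt)$, and conjugates $A_i$ to
\[
A_i'=\sum_{a\le i}H_{v_a,\zeta_{a,i}}.
\]
Here $\zeta_{1,i},\dots,\zeta_{i,i}$ is the basis of
$\langle\be_1^*,\dots,\be_i^*\rangle$ dual to $v_1,\dots,v_i$. The summands
commute, so $\phi_e(s)$ has only non-negative weights for each of the commuting
elements $A_i'$. It also has only non-positive weights for
$\sum_i(t_i-t_{i+1})A_i'$, where $t_{k+1}=0$. Fix $i$ with $t_i>t_{i+1}$. Then
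$A_i'$ annihilates $\phi_e(s)$, and hence so does each of its summands.

If we vary the single chord $v_a$, then $\zeta_{a,i}$ changes only by a scalar,
while the values of $v_a$ span $\bR^k$. By bilinearity, $H_{v,\zeta_{a,i}}$
annihilates $\phi_e(s)$ for all $v\in\bR^k$ and $a\le i$. Therefore so does
$H_{v,\be_1^*}$.

We have $\phi'(s)=E_{\gamma'(s)}\phi(s)$, so $E_{\gamma'(s)}\phi_e(s)=0$ by the
maximality of $e$. As
\[
[H_{v,\be_1^*},E_{\gamma'(s)}]=\pm E_v+\be_1^*(v)E_{\gamma'(s)},
\]
the vector $\phi_e(s)$ is annihilated by every $E_v$ and every $H_{v,\be_1^*}$.
This holds for all $s$, so it also holds for the derivative $\phi_e'(s)$. Thus
$\phi_e'(s)$ is annihilated by an $\mathfrak{sl}_2$-triple containing
$E_{\gamma'(s)}$, and lies in the image of $E_{\gamma'(s)}$. It must therefore
vanish. So $\phi_e$ is a constant vector in $\cW^+\cap\cW_{\le0}(\bt)$. Subtract it
from $w$, and induct on $e$.
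\end{proof}

As $\bff$ need not be analytic, we work on short intervals; compare \cite{SY}.
Given a small constant $\eps>0$, let $J\subset I$ be an interval of length
$r\asymp2^{-\eps t_0}$ with left endpoint $x_J$. Let $\bxi\in[0,1]^k$, and let
$\bP$ be the Taylor polynomial of $\bff+\bxi$ at $x_J$ of degree
$k+\lceil3/\eps\rceil$. Our estimates will be uniform in $J$ and $\bxi$.

\begin{lem}\label{expansion}
Let $\cW$ be a representation of $G$ with no non-zero fixed vector. If $\eps$ is
sufficiently small in terms of $\cW$, and $t_0$ is large, then
\[
\sup_{x\in J}|a_\bt u(\bP(x))w|\gg2^{\eps t_k}|w|\qquad(w\in\cW).
\]
\end{lem}

\begin{proof}
We first show that, for some $c>0$ and any curve $\tilde\gamma$ that is uniformly
close enough to one of the curves $\gamma$ in Lemma \ref{basic},
\begin{equation}\label{robust}
\sup_{s\in[0,1]}|a_\bt u(\tilde\gamma(s))w|\gg2^{ct_0}\dist(w,\cW^+).
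\end{equation}
Fix an ordered vector $\bt^*$ with $t_0^*=1$, and let $\pi$ be the projection to
$\cW_{>0}(\bt^*)$. The linear map $w\mapsto\pi u(\tilde\gamma(\cdot))w$ always
vanishes on $\cW^+\cap\cW_{\le0}(\bt^*)$. When $\tilde\gamma=\gamma$, it is
injective on a complement, by Lemma \ref{basic}. So the supremum norm of the image
of $w$ is $\gg\dist(w,\cW^+)$, uniformly for $\tilde\gamma$ near $\gamma$. If
$\bt/t_0$ is near $\bt^*$, then $a_\bt$ expands $\cW_{>0}(\bt^*)$ by a factor of at
least $2^{ct_0}$. Compactness gives \eqref{robust}.

The leading principal minors of the matrix $(f_i^{(j)}(x_J))$ are bounded away
from zero. Its triangular factorisation gives
\[
\bP(x_J+rs)=\bP(x_J)+B_1B_2\tilde\gamma(s),
\]
where $B_2=\diag(r,\dots,r^k)$, $\tilde\gamma=\gamma+O(r)$ on $[0,1]$, and $B_1$ is
lower triangular with positive diagonal and $|B_1^{\pm1}|\ll1$. Let $\hat B_i\in G$
be the positive multiple of $\diag(1,B_i)$ of determinant $1$, and put
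$w_1=\hat B_1^{-1}u(\bP(x_J))w$. Then $|w_1|\asymp|w|$. Since
$a_\bt\hat B_1a_\bt^{-1}$ is bounded,
\[
|a_\bt u(\bP(x_J+rs))w|\asymp
|\hat B_2a_\bt u(\tilde\gamma(s))\hat B_2^{-1}w_1|.
\]
Note that $\hat B_2$ preserves $\cW^+$. If $\dist(w_1,\cW^+)\ge|w_1|/2$, then
\eqref{robust} gives the lower bound $r^{O(1)}2^{ct_0}|w|$, which suffices when
$\eps$ is small.

Otherwise, take $s=0$. The projection of $w_1$ to $\cW^+$ has norm $\gg|w|$. A
weight vector in $\cW^+$ is annihilated by each $E_{j0}$, so its $H_j$-weights are
non-negative integers. They are not all zero, for then it would be fixed by $G$.
Hence $|a_\bt w_1|\gg2^{t_k}|w|$.
\end{proof}

The shift enters through the height
\[
\mathfrak h=\min_{q\in\bN}\ \min_{\by'\in q^{-1}\bZ^k}\
\max\{q,\ 2^{t_1}|y_1-y_1'|,\dots,2^{t_k}|y_k-y_k'|\}.
\]

\begin{lem}\label{affine}
Let $\cW$ be a representation of $\tilde G$ defined over $\bQ$, and let
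$\cW_\bZ\subset\cW_\bQ$ be a lattice. If $\eps$ is sufficiently small, then there
exists $c>0$ such that, for large $t_k$ and all $w\in\cW_\bZ$ not fixed by
$\tilde G$,
\[
Z:=\sup_{x\in J}|a_\bt u(\bP(x))\tau_{-\bb}w|\gg\min\{2^{t_k},\mathfrak h\}^c.
\]
\end{lem}

\begin{proof}
We may assume that $Z\le2^{ct_k}$. Let $X$ run through an integral basis of
$\mathfrak{sl}_{k+1}$. Split off the $G$-fixed part of $\tau_{-\bb}w$, and apply
Lemma \ref{expansion} to the rest. This shows that $1\ll|w|\ll Z$ and
$|X\tau_{-\bb}w|\ll Z2^{-\eps t_k}$. Regarding $\bR^{k+1}$ as the Lie algebra of
the translations, we have $\Ad(\tau_\bb)X=X-X\bb$. So $\bv=\bb$ solves the linear
system
\[
(X\bv)\cdot w=X\cdot w\qquad\text{for all }X
\]
up to an error of $O(Z2^{-\eps t_k})$. Its coefficients are $O(Z)$, and are
rational with bounded denominators.

If the translations fixed $w$, then $X\cdot w$ would be too small to be non-zero,
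and $\tilde G$ would fix $w$. Hence the map $\bv\mapsto\bv\cdot w$ is non-zero. As
$\mathfrak{sl}_{k+1}\bv=\bR^{k+1}$ for $\bv\ne\bzero$, the system has rank $k+1$.
Solving $k+1$ independent equations gives a rational point $\bb'$, of denominator
$q\ll Z^{O(1)}$, with $|\bb'-\bb|\ll Z^{O(1)}2^{-\eps t_k}$. Since $c$ is small,
integrality forces $\bb'$ to solve the whole system and to have $b_0'=0$.

Now $w'=\tau_{-\bb'}w$ is fixed by $G$. With $\bv=a_\bt(\bb'-\bb)$, we thus have
\[
a_\bt u(\bP(x))\tau_{-\bb}w=\tau_\bv w'=\sum_{i\ge0}\frac{\bv^i\cdot w'}{i!}.
\]
The terms lie in distinct $G$-isotypic components, namely those of the symmetric
powers of $\bR^{k+1}$, so $|\bv\cdot w'|\ll Z$. The map
$\bv'\mapsto\bv'\cdot w'$ on $\bR^{k+1}$ is $G$-equivariant and non-zero, hence
injective. It is also rational of height $\ll Z^{O(1)}$. Therefore
$|\bv|\ll Z^{O(1)}$, and so $\mathfrak h\ll Z^{O(1)}$.
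\end{proof}

\subsection{Proof of Theorem \ref{transfer}}

We may assume that $\|F\|_{\rm Lip}\le1$ and that $t_k$ is large. It suffices to
find a number $\mathfrak m$, independent of $\bxi\in[0,1]^k$, such that
\begin{equation}\label{common}
\int_IF(a_\bt\Lambda(\bff(x)+\bxi))\d x=\mathfrak m+O(2^{-ct_k}).
\end{equation}
Indeed, $\Lambda$ is $\bZ^k$-periodic, so we can then compare $\bxi=\bzero$ with
the average over $\bxi$.

Fix $\eps<1/2$ so that Lemmas \ref{expansion} and \ref{affine} apply to the
representations from Theorem \ref{equi}, where in the first case we discard the
trivial summand. Partition $I$ into intervals $J$ as above. On each of them,
replacing $\bff+\bxi$ by $\bP$ changes the integrand by $O(2^{-t_0})$. Put
$\rho=2^{-t_0-t_1}$ and $\beta_j=2^{t_j-t_1}f_j'(x_J)$, and choose a bounded
$z\in G$ with $zu(s\bbet)z^{-1}=u_s$. If $x\in J$ and
$0\le s\le T\le2^{\eps t_k/2}$, then
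\[
a_\bt u(\bP(x+\rho s))=u(s\bbet+O(Tr))\,a_\bt u(\bP(x)).
\]
The average over $J$ of the integrand in \eqref{common} is therefore
\begin{equation}\label{twisted}
\frac1{T|J|}\int_J\int_0^TF\bigl(z^{-1}u_sz\,a_\bt\Lambda(\bP(x))\bigr)\d s\d x
+O(2^{-\eps t_k/2}).
\end{equation}
Let $c_1>0$ be a small constant.

Suppose first that $\mathfrak h\le2^{c_1t_k}$, with the minimum attained at $q$
and $\by'$. Put $\bb'=(0,\by')$ and $\bv=a_\bt(\bb'-\bb)$. The function
\[
F_1(g\Gamma')=F\bigl(g(\bZ^{k+1}-\bb')+\bv\bigr)
\]
is well defined on $G/\Gamma'$, where $\Gamma'$ is the principal congruence
subgroup of level $q$. Both the index and $\|F_1\|_{\rm Lip}$ are
$\ll\mathfrak h^{O(1)}$. The integrand in \eqref{twisted} is
$F_1(z^{-1}u_sg(x)\Gamma')$, where $g(x)=za_\bt u(\bP(x))$. A lattice vector
outside the rational subspace of fixed vectors has distance $\gg1$ from it, so
Lemma \ref{expansion} gives \eqref{expanding} with $T=2^{c_2t_k}$, where $c_2$
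does not depend on $c_1$. If $c_1$ is small enough, then Theorem \ref{equi} with
$\sG=G$ gives \eqref{common} with $\mathfrak m=\int F_1$.

Now suppose $\mathfrak h>2^{c_1t_k}$. By Lemma \ref{affine}, the map
$g(x)=za_\bt u(\bP(x))\tau_{-\bb}$ satisfies \eqref{expanding} with
$T=2^{c_3t_k}$, where $c_3$ is small in terms of $c_1$. Theorem \ref{equi} with
$\sG=\tilde G$ gives \eqref{common} with $\mathfrak m=\int F$. \qed

\section{The Lebesgue case}\label{Leb}

For indices $\bi=(m,\bt)$ and $\bi'=(m',\bt')$, write $V=V_\bi$, $V'=V_{\bi'}$ and
\[
\Delta=|m-m'|+\sum_{j=1}^k|t_j-t_j'|.
\]
In this section we assume that
\begin{equation}\label{close}
\theta\ge m^{-1/4},\qquad t^-\ge\theta m,\qquad\Delta+|\log V|\ll\theta^2m,
\end{equation}
where $\theta$ is sufficiently small in terms of the implied constants. In
particular $m$ is large, and factors $m^{O(1)}$ can be absorbed into
$2^{O(\theta^2m)}$. We use the enlarged boxes
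\[
\cB_\bi^*=\{\bv:2^{m-1}\le v_0\le2^{m+2},\ |v_j|\le2^{2-t_j}\ (1\le j\le k)\}.
\]
The next lemma is a version of the classical overlap estimate; compare \cite{Gal}
and \cite[\S6]{CYu}.

\begin{lem}\label{overlap}
Assuming \eqref{close}, we have
\[
\int\#(\Lambda(\bxi)\cap\cB_\bi^*)\,\#(\Lambda(\bxi)\cap\cB_{\bi'}^*)\d\lam(\bxi)
\ll VV'+2^{-\Delta/6}\sqrt{VV'}.
\]
\end{lem}

\begin{proof}
Let $g=\gcd(n,n')$. Modulo $1$, the differences $(p+y)/n-(p'+y)/n'$ form a coset of
$(g/nn')\bZ$, each value being taken $g$ times. Hence
\[
\mu\{\xi\in I:\|n\xi-y\|\le\del,\ \|n'\xi-y\|\le\del'\}
\ll\del\del'+g\min\{\del/n,\del'/n'\}.
\]
There are $O(2^{m+m'}/g^2)$ relevant pairs $(n,n')$ for each $g$. The integral is
therefore at most a constant times
\[
VV'\sum_{g\ll2^{\min\{m,m'\}}}\frac1{g^2}\prod_{j=1}^k\left(1+\frac g{Q_j}\right),
\qquad Q_j=\max\{2^{m'-t_j},2^{m-t_j'}\}.
\]
Expand the product as a sum over subsets $\cS\subset\{1,\dots,k\}$. The empty set
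contributes $O(1)$ to the sum over $g$. A proper non-empty subset contributes
\[
\ll m2^{O(\Delta)}2^{-m+\sum_{j\in\cS}t_j}\le m2^{O(\Delta)}2^{-t^-}/V\ll1,
\]
by \eqref{close}. Finally,
\[
Q_1\cdots Q_k=2^{(k-1)(m+m')/2}\sqrt{VV'}\,\prod_{j=1}^k2^{|m+t_j-m'-t_j'|/2},
\]
so the full set contributes
\[
\ll(VV')^{-1/2}\,2^{-(k-1)|m-m'|/2}\prod_{j=1}^k2^{-|m+t_j-m'-t_j'|/2}
\le(VV')^{-1/2}2^{-\Delta/6}.\qedhere
\]
\end{proof}

\begin{prop}\label{correlation}
Assume \eqref{close}, and let $K\le m^{O(1)}$ be a positive integer. Then
\[
\int_I\min\{X_{\cB_\bi}X_{\cB_{\bi'}},K\}\d\mu\ll VV'+2^{-\Delta/6}\sqrt{VV'}.
\]
\end{prop}

\begin{proof}
For $1\le j\le K$, let $\cA_j$ be the set of affine lattices $\Lambda$ of covolume
$1$ with
\[
\#(\Lambda\cap a_\bt\cB_\bi)\,\#(\Lambda\cap a_\bt\cB_{\bi'})\ge j,
\]
and define $\cA_j^*$ in the same way using the enlarged boxes. For some
$R=2^{O(\theta^2m)}$, the boxes $a_\bt\cB_\bi$ and $a_\bt\cB_{\bi'}$ lie within $R$
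of the origin, and their $1/R$-neighbourhoods lie in $a_\bt\cB_\bi^*$ and
$a_\bt\cB_{\bi'}^*$. So $\cA_j^*$ contains a neighbourhood of $\cA_j$ of radius
$\gg R^{-2}$, and there is a function $F_j$ with
$1_{\cA_j}\le F_j\le1_{\cA_j^*}$ and $\|F_j\|_{\rm Lip}\ll R^2$. Apply Theorem
\ref{transfer} to each $F_j$, and sum. The main terms are bounded by Lemma
\ref{overlap}, and the total error is $O(KR^22^{-c\theta m})=O(VV')$.
\end{proof}

\section{The finale}\label{finale}

We now prove Theorem \ref{deviation}, and may assume that $M$ is large. With
$\alpha$ as in \S\ref{ETP}, put
\[
B=k+1+\frac{k+2}\alpha,\qquad c_0=\frac1{4B+4k+2},\qquad\theta=M^{-c_0/(8k)}.
\]
For an index $\bi=(m,\bt)$, let $L=L_m$ be the least power of two that is at least
$(m+1)M^{c_0}$. Call a subset of $I$ \emph{negligible} if it has measure
$O(\theta^{1/2})$. We shall show that, outside a negligible set,
\begin{equation}\label{goal}
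X_\cR-M=\sum_{\bi\in\cI}\bigl(X_{\cR_\bi}-\vol(\cR_\bi)\bigr)\ll\theta^{1/2}M.
\end{equation}
This gives the theorem with $c=c_0/(17k)$.

We shall apply Proposition \ref{local} to $O(L^k)$ indices for each $m$, always
with $SV_\bi\ge L^B$ and $2^m\ge L^B$. Each exceptional set then has measure
$O(L^{-k-2})$. Their union has measure $\ll\sum_mL_m^{-2}\ll M^{-2c_0}$, and so is
negligible.

\subsection{Large, early and tiny pieces}

If $V_\bi\ge L^B$, then Proposition \ref{local}(a) applies. By Lemma
\ref{pieces}(b), these indices contribute $O(M^{1-c_0})$ to \eqref{goal}.

Next, fix $m\le M^{c_0}$, so that $L\ll M^{2c_0}$, and consider the pieces with
$V_\bi<L^B$. If $2^m<L^B$, then their total volume and the number of points in them
are trivially $O(L^B)$. Otherwise, Lemma \ref{pieces}(c) covers them by
$O(L^{k-1})$ boxes with $V_\bi=L^B$, and Proposition \ref{local}(a) shows that both
quantities are $O(L^{B+k})$. Summing over $m\le M^{c_0}$ gives $O(M^{1/2})$.

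From now on $m>M^{c_0}$, so that $m<L\ll m^2$ and $\theta\ge m^{-1/4}$. Call an
index \emph{moderate} if $L^{-k-2}\le V_\bi<L^B$. Then $t_0=m+O(\log m)$, and
Proposition \ref{local} applies with $S=S_\bi=L^B/V_\bi\le m^{O(1)}$. Let $\cG_\bi$
be the union of the dyadic intervals in $I$ of length $S_\bi\rho_\bi$ that are not
contained in the exceptional set. Outside a negligible set, $x$ lies in every
$\cG_\bi$. Moreover,
\begin{equation}\label{first}
\int_{\cG_\bi}X_{\cB_\bi}\d\mu\ll V_\bi,\qquad
\sup_{\cG_\bi}X_{\cB_\bi}\ll L^B.
\end{equation}

For each $m$, the pieces with $V_\bi<L^{-k-2}$ are covered by $O(L^{k-1})$ boxes
with $V_\bi=L^{-k-2}$. Over all $m$, these boxes have total volume
$O(M^{-2c_0})$. By \eqref{first}, they contain no point of $\Lambda(\bff(x))$ unless
$x$ lies in a negligible set.

\subsection{Unbalanced pieces}

Only moderate indices in $\cI$ remain. For $\bt\in\bN^k$, both membership of this
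set and the value of $V_\bi$ depend only on $(m,t_0)$. Given these, there are
$\asymp m^{k-1}$ vectors $\bt$, of which $O(m^{k-2})$ have some coordinate equal to
a prescribed value. Lemma \ref{pieces}(b) therefore has the following
consequence.
\begin{itemize}
\item[$(*)$] Suppose that for each $m$ we are given a set of at most $\eta m$
integers. Then the sum of $V_\bi$, over the moderate $\bi=(m,\bt)\in\cI$ for which
one of $t_1,\dots,t_k$ lies in the given set, is $O(\eta M)$.
\end{itemize}
In particular, the moderate indices with $t^-<\theta m$ have
$\sum V_\bi\ll\theta M$. By \eqref{first} and Markov's inequality, they contribute
$O(\theta^{1/2}M)$ to \eqref{goal}, outside a negligible set.

\subsection{The remaining pieces}

Let $\cI_0$ be the set of moderate $\bi\in\cI$ with $t^-\ge\theta m$. For
$\bi\in\cI_0$, let $\mathbb E_\bi^{\rm f}$ and $\mathbb E_\bi^{\rm c}$ denote
averaging over the dyadic intervals of lengths $\rho_\bi/L$ and $S_\bi\rho_\bi$,
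respectively. Put
\[
Z_\bi=1_{\cG_\bi}\cdot
\bigl(\mathbb E_\bi^{\rm f}X_{\cR_\bi}-\mathbb E_\bi^{\rm c}X_{\cR_\bi}\bigr).
\]
By Proposition \ref{local}(b),
\[
\int_{\cG_\bi}|X_{\cR_\bi}-\vol(\cR_\bi)-Z_\bi|\d\mu\ll V_\bi/L.
\]
These errors sum to $O(M^{1-c_0})$. By the inequalities of Markov and Chebyshev,
\eqref{goal} will follow from the variance estimate
\begin{equation}\label{variance}
\int_I\Bigl(\sum_{\bi\in\cI_0}Z_\bi\Bigr)^2\d\mu\ll M^{2-c_0/4}.
\end{equation}

Write $\bi\sim\bi'$ if the ranges of scales $(\rho_\bi/L_m,S_\bi\rho_\bi)$ and
$(\rho_{\bi'}/L_{m'},S_{\bi'}\rho_{\bi'})$ intersect. If they do not, then there is
a dyadic partition on whose intervals one of $Z_\bi,Z_{\bi'}$ is constant and the
other has mean zero, so $\int Z_\bi Z_{\bi'}\d\mu=0$. If $\bi\sim\bi'$, then
$m\asymp m'$, because $t^+\le2m$ and $t'^+\le2m'$, and
\begin{equation}\label{linked}
m+t^+=m'+t'^++O(\log m).
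\end{equation}
Given $\bi$ and $m'$, this leaves $O(\log m)$ values for $t'^+$. So $(*)$ gives
\begin{equation}\label{few}
\sum_{\bi'\sim\bi}V_{\bi'}\ll\frac{\log m}mM\ll M^{1-c_0/2}.
\end{equation}

Divide $[0,2]^k$ into $O(\theta^{-2k})$ cubes of side at most $\theta^2$, and sort
$\cI_0$ into classes according to the cube containing $\bt/m$. If $\bi\sim\bi'$ lie
in the same class, then $\bt/m=\bt'/m'+O(\theta^2)$. Substituting this into
\eqref{linked} gives $m-m'\ll\theta^2m$, and then $\Delta\ll\theta^2m$. Thus
\eqref{close} holds.

If $|x'-x|\le\rho_\bi/L$, then $X_{\cR_\bi}(x')\le X_{\cB_\bi}(x)$, since the $j$th
coordinate of a counted point moves by $O(2^{-t_j}/L)$. Hence
$|Z_\bi|\ll1_{\cG_\bi}(X_{\cB_\bi}+V_\bi)$. For $\bi\sim\bi'$ in the same class,
\eqref{first} and Proposition \ref{correlation} now yield
\[
\int_I|Z_\bi Z_{\bi'}|\d\mu\ll V_\bi V_{\bi'}+2^{-\Delta/6}(V_\bi+V_{\bi'}).
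\]
For fixed $\bi$, we have $\sum_{\bi'}2^{-\Delta/6}\ll1$. Applying Cauchy--Schwarz to
the sum over the classes, and then \eqref{few} and Lemma \ref{pieces}(b), we obtain
\[
\int_I\Bigl(\sum_{\bi\in\cI_0}Z_\bi\Bigr)^2\d\mu
\ll\theta^{-2k}\bigl(M^{2-c_0/2}+M\bigr)\ll M^{2-c_0/4}.
\]
This is \eqref{variance}. Theorem \ref{deviation} is proved, and with it Theorem
\ref{main}. \qed

\end{document}
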